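\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\KS}{KS}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\CU}{\mathcal U}
\newcommand{\CT}{\mathcal T}
\newcommand{\CS}{\mathcal S}
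\newcommand{\CQ}{\mathcal Q}
\newcommand{\CK}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fO}{\mathfrak O}
\newcommand{\eps}{\varepsilon}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\til}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[The virtual class of moduli of stable surfaces]
{A canonical virtual class on moduli spaces of stable surfaces and surface pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a canonical virtual fundamental class on the
Koll\'ar--Shepherd-Barron moduli stack of stable surfaces, and on moduli
stacks of stable surface pairs with $\Q$-Cartier boundary components.
All semi-log-canonical singularities are allowed, and the surfaces are not
modified. Locally, the class is the Euler class of a section of a vector
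bundle over the smoothing components of the singularities. It has the
expected dimension and extends the Behrend--Fantechi class. The KSB and the
Viehweg stacks have different scheme structures, but we show that their
virtual classes agree.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space of surfaces of general type has expected dimension
$10\chi-2K^2$, and its actual dimension is often larger. To count surfaces
one needs a virtual fundamental class on a compactification. Donaldson
\cite{Don} asked for such a class on the moduli space of stable surfaces
introduced in \cite{KSB}.

The difficulty is local. The index one cover of a stable surface may have
simple elliptic, cusp or degenerate cusp singularities of large embedding
dimension. These have higher obstruction spaces \cite{Jia21}, so the natural
obstruction theory is not perfect, and the constructions of \cite{BF,LT} do
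not apply.

A perfect obstruction theory describes a moduli space locally as the zero
locus of a section of a vector bundle on a smooth space. We keep the vector
bundle and the section, but let the ambient space be singular. Up to a smooth
factor, it will be the deformation space of the singularities. Its smoothing
components have a fundamental cycle, and this is enough.

\subsection{General setup}\label{setup}
We work over $\C$, and Chow groups have rational coefficients. Let $M$ be a
moduli stack of one of the following kinds, with universal family
$\pi:\CX\to M$; see \cite[Chap.~6]{Kol}.
\begin{enumerate}
\item[(KSB)] Stable surfaces, in families where every $\omega^{[j]}$ is flat
and commutes with base change.
\item[(A)] Stable surface pairs $(X,\sum_{i=1}^r a_iD_i)$ with $K_X$ and all
$D_i$ being $\Q$-Cartier, in families where every
$\omega^{[j]}(\sum j_iD_i)$ is flat and commutes with base change.
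\item[(V)] Stable surfaces, in families where $\omega^{[m]}$ is invertible
for a fixed, sufficiently divisible $m$.
\end{enumerate}
We put $r=0$ in the first and third cases. We assume that $M$ is a separated
Deligne--Mumford stack of finite type on which every coherent sheaf is a
quotient of a vector bundle. The last condition holds for quotient stacks
with projective coarse space \cite{Kre}. So we may take the proper stacks
obtained by fixing the numerical invariants in (KSB) and (V). We may do the
same in (A) whenever $1,a_1,\dots,a_r$ are linearly independent over $\Q$,
and then the $\Q$-Cartier condition is automatic \cite[Secs.~6.4, 8.3]{Kol}.

The following number is locally constant on $M$, and we assume it constant:
$$
d:=10\chi(\CO_X)-2K_X^2+\sum_{i=1}^r\bigl(\chi(\CO_X(D_i))-\chi(\CO_X)\bigr).
$$

\begin{definition}
A point $x\in M$ is \emph{locally smoothable} if each formal germ of $X_x$
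has a deformation over $\C[[t]]$, of the kind allowed in $M$, whose generic
fiber is a local complete intersection (lci) with all $D_i$ Cartier.
\end{definition}

For $r=0$ this holds if the singularities have $\Q$-Gorenstein smoothings.
No global smoothing is required.

\subsection{The virtual class}

\begin{theorem}\label{th-main}
There is a canonical class $[M]^{\vir}\in A_d(M)$ with the following
properties.
\begin{enumerate}
\item It equals $0_E^![C]$, where $E$ is a vector bundle on $M$ and
$C\subset E$ is a closed cone of pure dimension $d+\rk E$. The image of $C$
in $M$ is the set of locally smoothable points. The class commutes with
restriction to open substacks.
\item On the open substack where $X$ is lci and the $D_i$ are Cartier, it is
the Behrend--Fantechi class. In case {\rm(KSB)} the same holds on every open
substack of locally smoothable surfaces whose index one covers are lci.
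\end{enumerate}
\end{theorem}

The cone has an intrinsic description, given in Definition~\ref{def-cone}.
It is swept out by the obstructions to globalizing local smoothings. The next
result shows how to compute it.

\begin{theorem}\label{th-local}
For every closed point $x\in M$ there are a complete noetherian local ring
$S$, a deformation over $S$ of the singularities of $X_x$, and a section
$s=(s_1,\dots,s_{\rk E})$ with $S/(s)=\wh\CO_{M,x}$, such that the following
hold. Let $\Spec S^{\sm}$ be the reduced union of those components of
$\Spec S$ whose generic fiber is lci with all $D_i$ Cartier.
\begin{enumerate}
\item Over $\wh\CO_{M,x}$, the cone $C$ is the normal cone of
$\Spec S^{\sm}/(s)$ in $\Spec S^{\sm}$, embedded in $E$ by $s$.
\item $S^{\sm}\neq0$ if and only if $x$ is locally smoothable. If $X_x$ is
normal and $r=0$, then $\Spec S$ agrees up to smooth factors with the product
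of the miniversal deformation spaces of the singularities.
\item Every component of $\Spec S^{\sm}$ has dimension $d+\rk E$.
\end{enumerate}
\end{theorem}

Theorem~\ref{th-local} is proved in Sections~\ref{models} and~\ref{dimension},
and the proof of Theorem~\ref{th-main} is completed in (\ref{proofs}).

\subsection{The KSB and the Viehweg stacks}
The KSB stack is a closed substack of the Viehweg stack with the same points,
so their Chow groups are equal. Altmann and Koll\'ar \cite{AK} showed that
their scheme structures differ, already at surfaces with cyclic quotient
singularities. Virtual classes usually depend on the scheme structure. Here
they do not.

\begin{theorem}\label{th-V}
The KSB stack and the Viehweg stack have the same virtual class.
\end{theorem}

\subsection{Implications for moduli spaces}
If $M$ is proper, the tautological classes of \cite{Ale25,Ale26} can be
integrated against $[M]^{\vir}$. This gives the invariants proposed by
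Donaldson, and their analogs for pairs. We also get the classical lower bound
for the number of moduli, at the boundary.

\begin{corollary}\label{cor-dim}
The locally smoothable points form a closed subset of $M$, and each of its
irreducible components $Z$ has dimension at least $d$. If all of them have
dimension $d$, then $[M]^{\vir}=\sum m_Z[Z]$ with positive integers $m_Z$.
\end{corollary}

\subsection{Earlier work}
The closest work is that of Jiang. Using the index one covering stacks of
\cite{Hac,AH}, he obtains a perfect obstruction theory where these are lci
\cite{Jia22}. For the other singularities he introduces auxiliary moduli
spaces of lci covers and birational lci models \cite{Jia22}, or of bubble
trees \cite{Jia26}, and defines a class on $M$ by push-forward. In
\cite{Jia26} this last step is stated subject to the independence of the
chosen presentation. Both papers leave the case of pairs open. Examples are
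computed in \cite{JT}. Our construction takes place on $M$ itself, is
independent of all choices, and covers pairs. It does not use the auxiliary
spaces, and we do not compare the classes outside the locus of
Theorem~\ref{th-main}(2).

Several ideas below have well known sources. Virtual cones were built from
formal Kuranishi models in \cite{LT} and glued through an obstruction sheaf in
\cite{Beh,CL}. Pulling back a cycle along a relative obstruction theory is the
subject of \cite{Man}. Our slices are relatives of the finite dimensional
models of \cite{Elk,GK,Dri}. The use of derivations to find the dimension of a
smoothing component comes from \cite{Wah,GL}.

We do not treat pairs whose boundary components fail to be $\Q$-Cartier.
Surfaces that are not locally smoothable do not contribute to our class.

\section{The obstruction sheaf and the cone}\label{sheaf}

\subsection{Decorations}
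Choose $m\ge2$ such that $mK_X$ and all $mD_i$ are Cartier for every member of
$M$. In cases (KSB) and (A) consider the sheaves
$$
F_\gamma=\omega^{[\gamma_0]}\bigl(\textstyle\sum\gamma_iD_i\bigr),
\qquad \gamma\in\{0,\dots,m\}^{r+1},
$$
and the sections $\CO\to F_{e_i}$, $i\geq 1$, that define the $D_i$. For each
$\gamma$ with $|\gamma|\ge2$ fix one \emph{product map}
$F_{\gamma-e_i}\otimes F_{e_i}\to F_\gamma$. In case (V) take only the sheaf
$\omega^{[m]}$ and the product map $\omega^{\otimes m}\to\omega^{[m]}$. We
call these data the \emph{decoration}.

A flat deformation of an $S_2$ sheaf on a surface is the push-forward of its
restriction to the complement of any finite set. Hence the infinitesimal
deformations of an open set $U\subset X_x$ allowed in $M$ are exactly the flat
deformations of $U$ with its decoration, where $\omega$ always deforms as the
relative dualizing sheaf. From now on, all deformations are of this kind.

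A point of a decorated scheme is \emph{good} if the scheme is lci there, all
the sheaves are invertible, and the product maps are isomorphisms. Near a good
point, a decoration amounts to $r$ line bundles with sections. Let
$B\subset\CX$ be the closed set of points that are not good in their fiber.
The fibers are nodal in codimension one, and the $D_i$ are Cartier there, so
$B$ is finite over $M$. Restricting deformations from $U$ to $U\setminus B$ is
fully faithful.

\subsection{The obstruction sheaf}
Let $j:\CX\setminus B\to\CX$ be the inclusion. On $\CX\setminus B$ put
$$
\T:=\operatorname{fiber}\Bigl(R\mathcal Hom(L_{\CX/M},\CO)\to
\textstyle\bigoplus_i\CO_{D_i}(D_i)\Bigr).
$$
This complex is perfect of amplitude $[0,1]$ and commutes with base change.
Denote its cohomology sheaves by $\CT^0$ and $\CT^1$. The support of $\CT^1$
has relative dimension at most one. The sheaf $j_*\CT^0$ is coherent, since
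vector fields extend across $B$.

A \emph{lattice} is a coherent subsheaf $\CS\subset R^1j_*\T$ that equals
$\CT^1$ outside $B$. Lattices exist and are closed under finite intersections.
Let $\T_\CS$ be the subcomplex of $\tau_{\le1}Rj_*\T$ with cohomology sheaves
$j_*\CT^0$ and $\CS$. We obtain a coherent sheaf on $M$,
$$
\Ob=\Ob_\CS:=R^2\pi_*\T_\CS .
$$

\subsection{Removing a divisor}\label{remove}
Let $\Spec R\to M$ be a morphism with $R$ noetherian. Let $H\subset X_R$ be
the support of a relatively ample Cartier divisor that misses $B$, and put
$U=X_R\setminus H$. Write $T^1(U)\subset\HH^1(U\setminus B,\T)$ for the first
order deformations of $U$, and $\partial$ for the boundary map to
$\HH^2_H(\T)$.

Consider a square zero extension of $R$ with ideal $N$. Outside $B$, liftings
exist locally and form a torsor under the Picard stack of $(\T\otimes N)[1]$,
see \cite{Ill}. So a lifting $U'$ of $U$ has a class
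$$
\ob(U')\in\HH^2_H(\T\otimes N).
$$
It vanishes if and only if $U'$ extends to a lifting of $X_R$, and the
extensions form a torsor under $\HH^1_H(\T\otimes N)$. Changing $U'$ by $\xi$
changes the class by $\partial\xi$.

The complex $\T_\CS\otimes^LN$ has cohomology in degrees $\le1$, and its first
cohomology sheaf lives in relative dimension $\le 1$. Thus it has no $\HH^3$
on $X_R$ and no $\HH^2$ on the affine scheme $U$. It follows that
$\HH^3_H(\T\otimes N)=0$ for all $N$, and therefore
$$
\HH^2_H(\T\otimes N)=\fO_H\otimes_RN,\qquad \fO_H:=\HH^2_H(\T).
$$
There is also a natural surjection $\fO_H\to\Ob\otimes R$. If $R$ is \'etale
over $M$, then
\begin{equation}\label{eq-ob}
\Ob\otimes R=\fO_H/\partial\,\Gamma(U,\CS).
\end{equation}
In particular, $\CS'\subset\CS$ gives a surjection $\Ob_{\CS'}\to\Ob_\CS$.

\subsection{Tests}
By a \emph{local ring} we mean a complete noetherian local $\C$-algebra with
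residue field $\C$. Deformations over local rings are formal, and obstruction
classes are the limits of those over the Artinian quotients. For a deformation
$U_T$, let $\Sigma(U_T)\subset\Spec T$ be the image of the locus of points
that are not good. This locus is finite over $T$.

Fix a vector bundle $E$ with a surjection $E\to\Ob$. Fix also a closed point
$x$, a divisor $H\subset X_x$ as above, and put $\wh R=\wh\CO_{M,x}$.

\begin{definition}\label{def-cone}
A \emph{test} consists of a local ring $T$, a proper ideal $J$, a local
homomorphism $\wh R\to T/J$, a deformation $U_T$ of $U_x$ lifting the induced
deformation over $T/J$, and an element
$$
z\in E\otimes J/J^2\quad\text{that lifts}\quad
\ob(U_{T/J^2})\in\Ob\otimes J/J^2 .
$$
It is a \emph{smoothing test} if $T$ is reduced and $\Sigma(U_T)$ is nowhere
dense. The element $z$ defines a morphism
$\Spec\gr_JT\to E\times_M\Spec\wh R$. We denote by $C_x$ the smallest closed
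subscheme through which these morphisms factor for all smoothing tests.
\end{definition}

We will show that, once $\CS$ is small enough, the $C_x$ are the completions of
one closed cone in $E$.

\section{Surfaces as families of finite algebras}\label{algebras}

Along a double curve, $T^1(U)$ is infinite dimensional. In this section we
show that all but finitely many directions are harmless, because they
integrate to flows.

\subsection{Structure constants}
A \emph{projection} consists of an \'etale morphism $\Spec R\to M$ and a finite
morphism $f:X_R\to\PP^2_R$ such that $H=f^{-1}(\ell)$ misses $B$, where $\ell$
is the line at infinity. Three general sections of a sufficiently ample line
bundle give a projection near any point. We can also make $H$ contain any given
divisor as in (\ref{remove}).

The push-forwards of the sheaves of the decoration are vector bundles, of rank
$n=\deg f$, and $f_*\omega=(f_*\CO)^\vee\otimes\omega_{\PP^2}$. Let $Y$ be the
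affine scheme of finite type that parametrizes the corresponding structures on
vector spaces. A point of $Y$ consists of a commutative algebra structure $A$
on $\C^n$, an $A$-module structure on $\C^n$ for each sheaf other than $\CO$
and $\omega$, and the $A$-multilinear maps of the decoration. For $\CO$ and
$\omega$ we use $A$ and $A^\vee$. Let $G$ be the product of the general linear
groups of these spaces and of a $\mathbb G_m$ that accounts for
$\omega_{\PP^2}$. The decorated surface defines a morphism
$\PP^2_R\to[Y/G]$.

After shrinking $\Spec R$, the bundles are trivial near the point $(1:0:0)$ of
$\ell$, hence after inverting a polynomial that is monic in one of the affine
coordinates $u,v$. By \cite[Thm.~3]{Qui} they are trivial on $\A^2_R$. So
$U_R$ is described by a morphism
$$
\sigma_R:\A^2_R=\Spec R[u,v]\to Y .
$$

Let $Y^\circ\subset Y$ be the open set where all points of $\Spec A$ are good.
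Then $\sigma_R^{-1}(Y\setminus Y^\circ)=f(B)$. A finite lci scheme with line
bundles and sections is unobstructed, with or without a marked point. Hence
$Y^\circ$ is smooth, and so is the total space of the universal finite scheme
over it.

For a local ring $T$, let $P_T$ be the $\fm_T$-adic completion of $T[u,v]$. A
deformation $\sigma_T:\Spec P_T\to Y$ of $\sigma_x$ gives a deformation $U_T$.
Every lifting of $U_T$ along a surjection $T'\to T$ comes from a lifting of
$\sigma_T$: lift $u$, $v$ and the bases. We choose such liftings tacitly,
compatibly with the choices already made. In particular, we get a surjection
$\Der(\CO_Y,P_T)\to T^1(U_T)$. As a map to $\HH^1(U_T\setminus B,\T)$ it is
$P_T$-linear, since on both sides multiplication by $h$ is the base change
$\eps\mapsto h\eps$. The same holds over $R[u,v]$.

\subsection{Flows}\label{flows}
Let $\fa$ be the reduced ideal of $Y\setminus Y^\circ$. Choose a finite
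dimensional $G$-stable space $\Theta$ that generates the module of vector
fields on $Y$ preserving $\fa$. It generates the tangent bundle of $Y^\circ$.
Put
$$
\fg=\C[u,v]\otimes\Theta,\qquad \fg_R=R[u,v]\otimes\Theta,\qquad
\fg_T=P_T\otimes\Theta .
$$
For a proper ideal $J\subset T$ and $g\in J\fg_T$, the automorphism $\exp(g)$
acts on the deformations $\sigma_T$. A \emph{$J$-flow} is a finite or
convergent composition of such automorphisms. It changes neither $U_{T/J}$ nor
the ideal $\sigma_T^*\fa$, so it preserves $\Sigma(U_T)$. Modulo $J^2$,
the flow $\exp(g)$ adds the first order deformation defined by $g$.

We build flows step by step along a filtration
\begin{equation}\label{eq-filt}
J=J_0\supset J_1\supset\cdots,\qquad J_i/J_{i+1}\cong\C,\qquad
T=\varprojlim T/J_i .
\end{equation}
By Artin--Rees, each $T/J_{i+1}\to T/J_i$ is a pull-back of a small extension
of Artin rings.

Let $\CQ\subset T^1(U_R)$ and $\CQ_x\subset T^1(U_x)$ be the images of $\fg_R$
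and $\fg$. We say that a lattice $\CS$ is \emph{small for $f$} if
$\Gamma(U_R,\CS)\subset\CQ$.

\begin{lemma}\label{lem-small}
For any lattice $\CS$, the lattice $I_B^N\CS$ is small for $f$ if $N\gg0$.
\end{lemma}

\begin{proof}
Let $Q_N$ be the image of $I_B^N\Gamma(U_R,\CS)$ in
$\HH^1(U_R\setminus B,\T)/\CQ$. These form a decreasing sequence of finite
$R[u,v]$-modules.

Fix a prime $\fp$ of $R[u,v]$. Over the strict henselization at $\fp$, the
cover splits as $U'\sqcup U''$, where $U'$ collects the components whose closed
point lies in $B$. Correspondingly, \'etale locally near $\sigma_R(\fp)$, the
stack of decorated algebras is a product of two such stacks. The second factor
is smooth, and $Y\setminus Y^\circ$ is pulled back from the first. Vector
fields along the second factor therefore preserve $\fa$, and they induce all
first order deformations of $U''$. So the summand $\Gamma(U'',\CS)$ maps to
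zero in $Q_0$. On $U'$, a power of $I_B$ is contained in $\fp\CO_{U'}$. Hence,
for every $c$, we have $(Q_N)_\fp\subset\fp^c(Q_0)_\fp$ if $N\gg0$.

The supports of the $Q_N$ stabilize. At a generic point $\fp$ of the limit,
the $(Q_N)_\fp$ have finite length for large $N$, so they stabilize to a
nonzero module. This contradicts Krull's intersection theorem. Thus the limit
is empty.
\end{proof}

If $\CS$ is small for $f$, then by \eqref{eq-ob} the module
$$
\Ob^f:=\fO_H/\partial\CQ
$$
is a quotient of $\Ob\otimes R$. A $J$-flow does not change the obstruction
class in $\Ob^f\otimes J/J^2$. Conversely, if $z$ lifts the class only in
$\Ob^f\otimes J/J^2$, a suitable $J$-flow turns the data into a test.
\emph{So in Definition~\ref{def-cone} we may replace $\Ob$ by $\Ob^f$ without
changing $C_x$.}

\subsection{Slices}

\begin{definition}
A \emph{slice} at $x$ is a local ring $S$ with a surjection $S\to\wh R$, with
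kernel $I$, and a lifting $\sigma_S$ of $\sigma_{\wh R}$, such that the
following holds.
\begin{enumerate}
\item[$(*)$] Let $T'\to T$ be a small extension of Artin rings with kernel
$N$, let $\varphi:S\to T$ be a local homomorphism, and let $U'$ be a lifting
of $\varphi^*U_S$. Then $\varphi$ has a lifting $\varphi'$ such that $U'$ and
$\varphi'^*U_S$ differ by an element of $N\otimes\CQ_x$.
\end{enumerate}
We write $S^{\sm}$ for the quotient of $S$ by the intersection of the minimal
primes outside $\Sigma(U_S)$.
\end{definition}

\begin{lemma}\label{lem-lift}
Let $S$ be a slice, $\varphi:S\to T/J$ a local homomorphism, and $U_T$ a
lifting of $\varphi^*U_S$. Then there are a lifting $\varphi':S\to T$ and a
$J$-flow that carries $U_T$ to a lifting isomorphic to $\varphi'^*U_S$. If $T$
is reduced and $\Sigma(U_T)$ is nowhere dense, then $\varphi'$ factors through
$S^{\sm}$.
\end{lemma}

\begin{proof}
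Apply $(*)$ along \eqref{eq-filt}. At step $i$, remove the difference by
$\exp(g)$ with $g\in J_i\fg_T$. The process converges. Flows preserve $\Sigma$,
so under the last assumption the generic points of $\Spec T$ map outside
$\Sigma(U_S)$.
\end{proof}

The next result gives slices at all points of a chart at once.

\begin{proposition}\label{prop-slice}
After shrinking $\Spec R$, there are an excellent ring $S$, complete along an
ideal $I$ with $S/I=R$, and an $I$-adic lifting $\sigma_S$ of $\sigma_R$, whose
completion at every closed point is a slice.
\end{proposition}

\begin{proof}
Write $Y=\Psi^{-1}(0)$, where $\Psi:\V\to\V'$ is an equivariant polynomial map
of representations of $G$. On $Y$ we have the complex of trivial bundles
$\Theta\to\V\to\V'$, given by evaluation $\theta$ and by $d\Psi$. It induces a
complex of vector bundles $\CC^0\to\CC^1\to\CC^2$ on $\PP^2_R$. Since $\ell$
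maps to $[Y^\circ/G]$, the restriction of this complex to $\ell$ is exact in
the middle, with locally free kernels, images and cokernels.

Filter $\Gamma(\A^2_R,\CC^i)$ by the order $k$ of the pole along $\ell$. By
Serre vanishing there is a $k_0$ such that
$\Lambda_0:=\Gamma(\PP^2_R,\CC^1(k_0))$ is projective, and such that for
$k>k_0$ the graded pieces are $\Gamma(\ell,\CC^i(k))$. We may assume that these
form a complex of projective $R$-modules which is exact in the middle and whose
images are direct summands. Choose splittings in each degree and lift them. We
obtain
$$
\V\otimes R[u,v]=\Lambda_0\oplus\theta(\Delta)\oplus\Lambda',\qquad
\Delta\subset\fg_R,
$$
where $\theta$ is injective on $\Delta$ and $d\Psi|_{\Lambda'}$ has a left
inverse $p$. After shrinking, $\Lambda_0$, $\Delta$ and $\Lambda'$ are free. In
infinite rank this is Bass's theorem \cite{Bas}.

Write $R=O/\mathfrak j$ with $O$ smooth. Lift $p$ and the bases of these three
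modules to $O$, and lift $\sigma_R$ to $\til\sigma\in\V\otimes O[u,v]$. Let
$\lambda_0$ be the coordinates on $\Lambda_0$, and let $\wh O$ be the
completion of $O[\lambda_0]$ along $\mathfrak M=(\mathfrak j,\lambda_0)$.
Modulo $\mathfrak M$, the equation
\begin{equation}\label{eq-impl}
p\,\Psi(\til\sigma+\lambda_0+\lambda')=0
\end{equation}
holds at $\lambda'=0$, and its derivative in $\lambda'$ is the identity. By
successive approximation it has a unique $\mathfrak M$-adic solution
$\lambda'\equiv0$. Let $S$ be the quotient of $\wh O$ by all coefficients of
$\Psi(\til\sigma+\lambda_0+\lambda')$. Put $I=\mathfrak MS$ and
$\sigma_S=\til\sigma+\lambda_0+\lambda'$. Then $S/I=R$, and $S$ is excellent
by \cite{Val}.

Let $T$ be Artinian, $\psi:O\to T$ a homomorphism centered at $x$, and $\sigma$
a deformation of $\sigma_x$ over $T$. Again by successive approximation, there
is a unique $g\in\fm_T\otimes\Delta$ with
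$$
\exp(-g)\sigma-\til\sigma\in\fm_T\otimes(\Lambda_0\oplus\Lambda').
$$
The solution of \eqref{eq-impl} is unique over $T$ as well. So
$\sigma=\exp(g)\varphi^*\sigma_S$ for a unique pair $(g,\varphi)$ with
$\varphi:S\to T$ extending $\psi$.

Now take the data of $(*)$. Lift $\varphi|_O$ to $T'$, represent $U'$ by a
lifting $\sigma'$ of $\varphi^*\sigma_S$, and write
$\sigma'=\exp(g)\varphi'^*\sigma_S$. Uniqueness over $T$ shows that $\varphi'$
lifts $\varphi$ and that $g\in N\otimes\Delta$.
\end{proof}

\subsection{Passing to the singularities}\label{germs}
The obstruction to lifting $\sigma$ along a small extension lies in
$\Ext^1(L\sigma_x^*L_Y,\C[u,v])$. Modulo $\fg$, the liftings form a torsor
under the cokernel of $\fg\to\Der(\CO_Y,\C[u,v])$. Both modules have finite
length and are supported on $f(B_x)$. They do not change if we complete
$\C[u,v]$ along $f(B_x)$. So $(*)$ and Lemma~\ref{lem-lift} also hold, with
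completed flows, for the union $\wh U$ of the formal germs of $X_x$ over
$f(B_x)$. The germs of $\wh U$ outside $B$ are good and unobstructed.

We deduce Theorem~\ref{th-local}(2) for every slice $S$. If $x$ is locally
smoothable, Lemma~\ref{lem-lift} gives a map $S^{\sm}\to\C[[t]]$, so
$S^{\sm}\ne0$. Conversely, if $S^{\sm}\ne0$, a general arc in $\Spec S^{\sm}$
gives the required deformations.

If $X_x$ is normal and $r=0$, then $T^1(\wh U)$ is finite dimensional. Let
$g_1,\dots,g_k\in\fg$ span the image of $\fg$ in it, and consider the family
$\exp(\sum y_ig_i)\sigma_S$ over $S[[y]]$. Its Kodaira--Spencer map is
surjective. If a pull-back of this family lifts along a small extension, then
so does the map from $S[[y]]$: undo the flow and apply $(*)$. Hence the family
is versal for $\wh U$, and $S[[y]]$ is a power series ring over the miniversal
base.

\section{Construction of the cone}\label{cone}

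\subsection{The cone on a chart}
Let $\CS$ be small for $f$, and take $S$ from Proposition~\ref{prop-slice}. The
set $\Sigma(U_S)$ is the support of the finite $S$-module defined by
$\sigma_S^*\fa$. Define $S^{\sm}$ as before. By excellence, its formation
commutes with completion.

Lift the obstruction class of $U_{S/I^2}$ to $s\in E\otimes I/I^2$. Choose a
free $R$-module $E_1$ and a map $\rho:E_1\to E$ whose image is
$\ker(E\to\Ob^f)$. Let $C_f\subset E|_{\Spec R}$ be the scheme theoretic image
of
\begin{equation}\label{eq-image}
s+\rho:\ \Spec(\gr_IS^{\sm})\times_RE_1\longrightarrow E .
\end{equation}

\begin{proposition}\label{prop-alg}
For every closed point $x$ of $\Spec R$, the base change of $C_f$ to $\wh R$ is
$C_x$.
\end{proposition}

\begin{proof}
Scheme theoretic images commute with this flat base change. Over $\wh R$, the
map \eqref{eq-image} comes from a smoothing test: take $T=\wh S^{\sm}[[y]]$,
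where the $y$ are coordinates on $E_1$, and $J=(I,y)$. This gives one
inclusion.

Given any smoothing test, apply Lemma~\ref{lem-lift} to
$\wh S\to\wh R\to T/J$. We get $\varphi:\wh S^{\sm}\to T$ with
$\varphi(I)\subset J$. The elements $z$ and $\varphi(s)$ have the same class in
$\Ob^f\otimes J/J^2$, so their difference comes from $E_1\otimes J/J^2$. Hence
the test factors through \eqref{eq-image}.
\end{proof}

\subsection{Changing the divisor}

\begin{lemma}\label{lem-H}
Let $f$ and $f'$ be projections at $x$ with $H\subset H'$, and let $\CS$ be
small for $f'$. Then $H$ and $H'$ give the same $C_x$.
\end{lemma}

\begin{proof}
A test on $U$ restricts to a test on $U'=X\setminus H'$ with the same $z$ and
the same $\Sigma$.

Conversely, take a test on $U'$. We work over a common \'etale neighborhood
$\Spec R$. Since $U$ and $U'$ are affine, the argument of (\ref{remove}) shows
that
$$
\Gamma(U',\CS)\to\HH^2_{H'\cap U}(U\setminus B,\T)
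$$
is surjective and that its target commutes with base change. Suppose that the
deformation has been extended to $U$ over $T/J_i$, as it is for $i=0$. The
obstruction to extending it over $T/J_{i+1}$ lies in the fiber at $x$ of this
target. We kill it by a flow $\exp(tg)$ for $f'$. Here $t\in J_i$, and $g$ is a
lift to $T$ of an element of $\fg_R$ whose class lies in $\Gamma(U',\CS)$. Such
an element exists because $\CS$ is small. By \eqref{eq-ob}, this flow does not
change the class in $\Ob\otimes J/J^2$. In the limit we get a test on $U$ with
the same $T$, $J$, $z$ and $\Sigma$.
\end{proof}

\subsection{Gluing}\label{glue}
Cover $M$ by finitely many projections as in Proposition~\ref{prop-slice}.
Choose a lattice $\CS$ that is small for all of them, and a surjection
$E\to\Ob_\CS$.

Suppose that $\CS'\subset\CS$, and that $E'$ is a vector bundle with
surjections onto $E$ and $\Ob_{\CS'}$ which agree in $\Ob_\CS$. The map
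\eqref{eq-image} involves only $E\to\Ob^f$. Hence
\begin{equation}\label{eq-pre}
\text{the cone $C_f$ in $E'$ is the preimage of the cone $C_f$ in $E$.}
\end{equation}

Let $f_1$ and $f_2$ be two of our projections at $x$. Choose a third one, $f'$,
with $H'\supset H_1\cup H_2$. Choose $\CS'\subset\CS$ small for $f'$, and $E'$
as above. By Proposition~\ref{prop-alg} and Lemma~\ref{lem-H}, the cones of
$f_1$ and $f_2$ in $E'$ agree over $\wh R$. By \eqref{eq-pre}, so do their
cones in $E$. Thus the $C_f$ descend to a closed cone $C\subset E$, and we
define
$$
[M]^{\vir}:=0_E^![C].
$$
Any two systems of choices are dominated by a third one. By \eqref{eq-pre} the
class is independent of all choices, and it commutes with restriction to open
substacks.

\section{Local models}\label{models}

In this section and the next we fix $x$ and a projection, and write $R$ for
$\wh R$ and $\fm$ for its maximal ideal. We view $E$ as a free $R$-module and
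put $\CK=\ker(E\to\Ob^f)$.

Let $S$ be a slice, and let $s\in E\otimes I$ lift the obstruction class in
$\Ob^f\otimes I/I^2$. A tangent vector $v\in\Der(S,\C)$ has a Kodaira--Spencer
class $\KS(v)\in T^1(U_x)$. The vectors that kill $I$ form $T_xM$.
Differentiating $s$ gives maps
$$
ds:\Der(S,\C)\to E(x),\qquad ds:\Der(S,S)\to E .
$$
Obstruction classes are natural, so $ds(v)$ and $\partial\KS(v)$ agree in
$\Ob^f(x)$, and similarly for derivations of $S$.

\subsection{Lifting tangent vectors}\label{liftv}
Let $g\in\fg_S$, and let $\iota$ be an isomorphism between $v^*U_S$ and the
first order deformation of $U_x$ defined by $g$. Apply Lemma~\ref{lem-lift} to
$S[\eps]\to S\oplus\C\eps$ and to the deformation of $U_S$ defined by $g$. We
get a derivation $\delta$ of $S$ lifting $v$, and an element
$g'\in\fm_S\fg_S$, such that $\iota$ lifts to an isomorphism between
$\delta^*U_S$ and the deformation defined by $g+g'$. In particular,
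$ds(\delta)\in\CK$.

\begin{proposition}\label{prop-model}
One can choose $S$ and $s$ such that the entries of $s$ generate $I$ and
$\CK\subset ds(\Der(S,S))$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $w_1,\dots,w_k$ generate $\CK$. Replace $S$, $I$ and $s$ by
$S[[y]]$, $(I,y)$ and $s+\sum y_iw_i$. Then
\begin{equation}\label{eq-tang}
ds(\Der(S,\C))\supset\ker\bigl(E(x)\to\Ob^f(x)\bigr).
\end{equation}

\emph{Step 2.} If $s$ does not generate $I$, there is a nonzero $S$-linear map
$\lambda:I\to\C$ that kills its entries. For the small extension
$S/\ker\lambda\to R$, the obstruction class in $\Ob^f(x)$ is zero. After adding
an element of $\CQ_x$, the deformation of $U$ therefore extends to $X$. This
gives a section $R\to S/\ker\lambda$. Subtracting the resulting map
$S\to R\to S/\ker\lambda$ from the quotient map, we get a tangent vector $v$
with
$$
v|_I=\lambda,\qquad \KS(v)\in\CQ_x,\qquad ds(v)=0 .
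$$
Choose $h\in I$ with $\lambda(h)=1$. Then $S/(h)$ is again a slice, because in
$(*)$ we can correct $\varphi'$ by a multiple of $v$. Condition
\eqref{eq-tang} persists, and the embedding dimension drops. After finitely
many steps, $s$ generates $I$.

\emph{Step 3.} By Nakayama's lemma, it remains to write any $w\in\CK$ as
$ds(\delta)$ modulo $\fm\CK$, with $ds(\delta)\in\CK$. By \eqref{eq-tang} we
have $w(x)=ds(v)$ for some $v$. Then $\partial\KS(v)\in\partial\CQ_x$. After
subtracting a vector of $T_xM$ from $v$, we have $\KS(v)\in\CQ_x$. Using
(\ref{liftv}), we reduce to the case $w\in\CK\cap\fm E$.

Now $w\in E\otimes\fm$. Lift its class in $\Ob^f\otimes\fm$ to
$\zeta\in\fO_H\otimes\fm$. Since $w\in\CK$, the image of $\zeta$ in $\fO_H$ is
$\partial g$ for some $g\in\fg_R$. Let $U'$ be the deformation over $R[\eps]$
defined by $g$. Its obstruction vanishes modulo $\fm$, so its restriction to
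$R\oplus\C\eps$ extends to $X$. Each such extension has an obstruction to
extending further along $U'$. This lies in $\fO_H\otimes\fm$ and maps to
$\partial g$. The extensions form a torsor under $\HH^1_H(\T\otimes\C)$, which
changes the obstruction through the connecting map in the exact sequence
$$
\HH^1_H(\T\otimes\C)\to\fO_H\otimes\fm\to\fO_H .
$$
So we can choose the extension whose obstruction is $\zeta$.

This extension is induced by a vector $v\in T_xM$, and it comes with an
isomorphism $\iota$ as in (\ref{liftv}). Lift $g$ to $\fg_S$ and take the
resulting $\delta$ and $g'$. The homomorphism
$\mathrm{id}+\eps\delta:S\to R[\eps]$ maps $I$ into $\fm\eps$. Compute the
obstruction class of the pulled back family in $\Ob^f\otimes\fm$ in two ways.
By naturality it is the class of $ds(\delta)$. By construction it is the class
of $\zeta+\partial g'$, which is that of $w$. Thus $w-ds(\delta)$ lies in the
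kernel of $E\otimes\fm\to\Ob^f\otimes\fm$, and this kernel is $\fm\CK$.
\end{proof}

\subsection{Proof of Theorem \ref{th-local}(1)}\label{prooflocal}
Take $S$ and $s$ from Proposition~\ref{prop-model}. If $S^{\sm}\neq 0$, they
give a smoothing test over $S^{\sm}$. So $C_x$ contains the normal cone
$\Spec\gr_IS^{\sm}\subset E$.

For any smoothing test, Lemma~\ref{lem-lift} gives $\varphi:S^{\sm}\to T$ such
that $z-\varphi(s)$ comes from $\CK\otimes J/J^2$. Hence
$$
z-\varphi(s)\equiv\textstyle\sum_i t_i\,ds(\delta_i)\pmod{J^2},\qquad t_i\in J .
$$
In characteristic zero, derivations preserve minimal primes. So the $\delta_i$
act on $S^{\sm}$, and the Taylor series
$$
\varphi'(a)=\sum_\alpha\frac{t^\alpha}{\alpha!}\,
\varphi\bigl(\delta_1^{\alpha_1}\cdots\delta_k^{\alpha_k}a\bigr)
$$
defines a homomorphism $S^{\sm}\to T$. It agrees with $\varphi$ modulo $J$, and
$\varphi'(s)\equiv z$ modulo $J^2$. Thus the test factors through the normal
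cone. \qed

\subsection{Comparison with the Behrend--Fantechi class}\label{BFcomp}
At the points considered in Theorem~\ref{th-main}(2), the surface or its index
one covering stack is lci. The perfect obstruction theory is given by the
tangent complex of this stack, or by $\T$ if $B$ is empty; see
\cite[Sec.~3]{Hac} and \cite{BF,Jia22}. Its obstruction sheaf is
$$
\Ob^{\rm BF}=\fO_H/\partial T^1(U_R),
$$
a quotient of $\Ob^f$, and its obstruction classes are the images of ours. The
affine surface $U_x$ is unobstructed. By $(*)$ the ring $S$ is regular, and so
$S=S^{\sm}$.

The Behrend--Fantechi class is $0_E^!$ of a cone in $E$, see
\cite[Sec.~2.1]{Beh}. Locally, this cone is obtained by embedding $M$ in a
smooth space, mapping the normal cone to $E$ by a lift of the obstruction
class, and translating by $\ker(E\to\Ob^{\rm BF})$. We use the embedding in
$\Spec S$. It then suffices to show that $\Spec\gr_IS$ is invariant under these
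translations.

A first order deformation of $U_R$ lifts to one of $U_S$, because there are no
obstructions. By Lemma~\ref{lem-lift}, up to $\fg_S$ it is induced by a
derivation of $S$. Together with $\CK\subset ds(\Der(S,S))$, this gives
$\ker(E\to\Ob^{\rm BF})\subset ds(\Der(S,S))$. The Taylor series of
(\ref{prooflocal}) shows that the normal cone is invariant under translation by
any $ds(\delta)$.

\section{The dimension of the smoothing components}\label{dimension}

We prove Theorem~\ref{th-local}(3). Take $S$ and $s$ from
Proposition~\ref{prop-model}, and let $W$ be a component of $\Spec S^{\sm}$.
A local smoothing need not extend to $X_x$. We will instead use it to build an
lci surface on which Riemann--Roch applies.

\subsection{Reduction to an index}

\begin{lemma}\label{lem-reg}
$\Spec S$ is regular outside $\Sigma(U_S)$.
\end{lemma}

\begin{proof}
Write $S=O/\mathfrak k$ with $O$ a power series ring, and put
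$N=\mathfrak k/\mathfrak k^2$. The obstruction to lifting $\sigma_S$ to
$O/\mathfrak k^2$ lies in $\Ext^1(L\sigma_S^*L_Y,P_S\otimes N)$. This is a
finite $P_S$-module supported where $\sigma_S$ leaves $Y^\circ$. So, for
$\fp\notin\Sigma(U_S)$, it is killed by some $h\in S\setminus\fp$. Hence
$\sigma_S$ lifts to the push-out of the extension $O/\mathfrak k^2$ along
$h:N\to N$. By Lemma~\ref{lem-lift} this push-out splits. That is,
multiplication by $h$ on $N$ comes from a derivation $O\to N$. So the conormal
map is split injective at $\fp$, and the Jacobian criterion applies.
\end{proof}

Choose an arc $\Spec\C[[t]]\to W$ whose generic point is outside
$\Sigma(U_S)$. Let $\CU$ be the induced family, given by $\sigma$, and let
$L\subset T^1(U_x)$ be the image of $T^1(\CU)$. It contains $\CQ_x$.

By Lemma~\ref{lem-reg}, the module $\Der(S,\C[[t]])$ is free of rank $\dim W$.
Its reduction modulo $t$ injects into $\Der(S,\C)$. By Lemma~\ref{lem-lift},
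the image consists exactly of the $v$ with $\KS(v)\in L$. Since $\KS$ is
surjective modulo $\CQ_x$, we obtain
\begin{equation}\label{eq-wahl}
\dim W=\dim\Der(S,\C)-\dim T^1(U_x)/L .
\end{equation}

For a subspace $L'\subset T^1(U_x)$ of finite codimension, put
$$
\ind L':=\dim\{v\in T_xM: v|_{U}\in L'\}-\dim\fO_H(x)/\partial L' .
$$
The sequence $T_xM\to T^1(U_x)\to\fO_H(x)$ is exact, so
$\ind T^1(U_x)-\ind L'$ is the codimension of $L'$. The kernel of
$ds:\Der(S,\C)\to E(x)$ is $T_xM$. By \eqref{eq-tang}, its cokernel is
$\fO_H(x)/\partial T^1(U_x)$. Together with \eqref{eq-wahl} this gives
\begin{equation}\label{eq-ind}
\dim W-\rk E=\ind L .
\end{equation}

\subsection{Making the total space almost regular}
Let $\theta_1,\dots,\theta_k$ be a basis of $\Theta$, and put
$\mathbb K=\C(\tau_1,\dots,\tau_k)$. Extend scalars to $\mathbb K$ and replace
$\sigma$ by
$$
\sigma'=\exp\bigl(t\textstyle\sum\tau_i\theta_i\bigr)\sigma .
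$$
The flow identifies the first order deformations of $\sigma$ and $\sigma'$, and
it is the identity modulo $t$. So $L$ does not change. We claim that the new
total space $\CU$, which is finite over $P=\mathbb K[u,v][[t]]$, has only
finitely many singular points.

First regard $\sigma'$ as a map from the spectrum of $\C[\tau,u,v][[t]]$. Where
$t\ne0$, it maps to $Y^\circ$. The module generated by $\Theta$ is closed under
brackets. Hence the derivative of $\sigma'$ in $\tau_i$ is $t\theta_i$ plus
$t^2$ times a combination of the $\theta_l$. So, where $t\neq0$, these
derivatives generate $\sigma'^*T_{Y^\circ}$. The universal finite scheme over
$Y^\circ$ has smooth total space. By the Jacobian criterion, its pull-back is
regular where $t\ne0$. This persists over $P$, which is a completion of a
localization of an excellent ring.

In codimension one, the special fiber is smooth or nodal. At the generic point
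of a double curve, some $\theta_i$ smooths the node to first order. Since the
$\tau_i$ are independent, so does $\sigma'$, and the total space is regular
there. This proves the claim.

Let $\rho:\til\CU\to\CU$ be a projective resolution that is an isomorphism over
the regular locus \cite{Tem}. Its special fiber agrees with $U_x$ outside a
finite set. Glue it to the complement of this set in $X_x$. We obtain a
projective lci surface $\til X$ over $\mathbb K$, possibly nonreduced. The
closures of the $D_i$ in $\til\CU$ are Cartier and give Cartier divisors
$\til D_i$ on $\til X$. Let $\til\T$ be the tangent complex of
$(\til X,\til D_i)$. On $\CU$ and $\til\CU$, tangent complexes are taken
relative to $\mathbb K[[t]]$ and with continuous derivations.

\subsection{Comparing Euler characteristics}\label{euler}
We use the following observation. Let $Z\subset\A^2_{\mathbb K}$ be finite.
Suppose given bounded coherent complexes on $\PP^2_{\mathbb K}\setminus Z$ and
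on $\Spec P\setminus Z$, where the second restricts to the first along $t=0$.
Extend the second one to $\Spec P$, take its derived restriction to $t=0$, and
glue this to the first. \emph{The Euler characteristic of the result does not
depend on the extension.} Indeed, two extensions are linked by maps whose cones
have cohomology of finite length. On a module of finite length, the kernel and
the cokernel of $t$ have the same dimension.

Apply this to $f_*\CO$, to $f_*\CO(D_i)$ and to $f_*\omega^{[jm]}$. One
extension is given by the flat sheaves on $\CU$, and another by $R\rho_*$ of
the corresponding line bundles on $\til\CU$. We get
\begin{equation}\label{eq-num}
\chi(\CO_{\til X})=\chi(\CO_X),\qquad
\chi(\CO(\til D_i))=\chi(\CO(D_i)),\qquad K_{\til X}^2=K_X^2 .
\end{equation}
The last equality comes from the leading coefficients in $j$.

Next apply it to $f_*\T$. The extension coming from $\til\CU$ gives
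$\chi(\til X,\til\T)$. A second extension is the subcomplex $\mathbb S$ of
$\tau_{\le1}R\Gamma(\CU\setminus B,\T)$ with the same $H^0$ and with
$H^1=T^1(\CU)$. Recall that $T^1(\CU)$ is a finite $P$-submodule of
$\HH^1(\CU\setminus B,\T)$, and that it is everything outside $f(B)$.

This submodule is $t$-saturated. To see this, suppose that
$t\xi\in T^1(\CU)$. Modulo $t$, this deformation has a trivialization outside
$B$, hence everywhere. Lift the coordinates and bases that it provides. Then
the structure constants have the form $\sigma'+t\eps\sigma_1$. As $t$ is a
nonzerodivisor on $P$, the map $\sigma'+\eps\sigma_1$ also satisfies the
equations of $Y$, and it represents $\xi$.

It follows that the derived restriction of $\mathbb S$ to $t=0$ has
$H^0=\HH^0(U_x\setminus B,\T)$ and $H^1=L$. Near $\ell$, the glued complex is
$f_*\T$. Compare its local cohomology sequence along $\ell$ with that of $\T$
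on $X_x\setminus B$. Its $\HH^0$ vanishes, since there are no infinitesimal
automorphisms. Its $\HH^1$ and $\HH^2$ are
$$
\{v\in T_xM:v|_U\in L\}\qquad\text{and}\qquad\fO_H(x)/\partial L ,
$$
and there is no other cohomology. Therefore
\begin{equation}\label{eq-chi}
\ind L=-\chi(\til X,\til\T).
\end{equation}

Finally, Riemann--Roch holds on the projective lci surface $\til X$
\cite[Cor.~18.3.1]{Ful}. For its virtual tangent bundle, it gives
$12\chi(\CO)=c_1^2+c_2$ and $\chi(T_{\til X})=2\chi(\CO)+c_1^2-c_2$. Hence
$$
-\chi(\til X,\til\T)=10\chi(\CO_{\til X})-2K_{\til X}^2+
\sum_i\bigl(\chi(\CO(\til D_i))-\chi(\CO_{\til X})\bigr).
$$
By \eqref{eq-num} this equals $d$. Now \eqref{eq-ind} and \eqref{eq-chi} give
$\dim W=d+\rk E$. With (\ref{germs}) and (\ref{prooflocal}), this proves
Theorem~\ref{th-local}. \qed

\subsection{Proof of Theorem \ref{th-main} and Corollary \ref{cor-dim}}
\label{proofs}
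The class was constructed in (\ref{glue}). By Theorem~\ref{th-local}, the cone
$C$ is locally a normal cone in a scheme of pure dimension $d+\rk E$, so it has
the same pure dimension. It is nonempty exactly over the locally smoothable
points. This proves Theorem~\ref{th-main}(1), and part (2) is (\ref{BFcomp}).

The locally smoothable locus is the intersection of $C$ with the zero section,
so it is closed. Locally it is cut out by $\rk E$ equations in
$\Spec S^{\sm}$, so its components have dimension at least $d$. If they all
have dimension $d$, then the components of $C$ are the bundles $E|_Z$, with
positive multiplicities. \qed

\section{The Viehweg stack}

We prove Theorem~\ref{th-V}. The point is that smoothing tests have reduced
base, even though $T/J$ is usually not reduced.

\subsection{Deformations over reduced local rings}
A flat family of finite type over a reduced base, with semi-log-canonical
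fibers and invertible $\omega^{[m]}$, satisfies the KSB condition; see
\cite[3.1]{Kol} and \cite[Thm.~1]{AK}. The same holds for a formal
V-deformation $U_T$ over a reduced local ring $T$. Indeed, fix $k$. By
Popescu's approximation theorem \cite{Pop}, the map $\sigma_T$ agrees modulo
$\fm_T^k$ with a map to $Y$ from an \'etale neighborhood of $\A^2_\C$ in
$\A^2_T$. This map defines a family of finite type, to which the first
statement applies near the closed fiber. So $U_{T/\fm_T^k}$ is a
KSB-deformation for every $k$.

\subsection{Proof of Theorem \ref{th-V}}
The two moduli problems have the same set $B$, and the KSB condition is
automatic outside it. So in every smoothing test for (V), the family $U_T$ is a
KSB-deformation and $\Spec T/J$ maps to the KSB stack. Thus the two problems
have the same triples $(T,J,U_T)$.

Choose projections, a small lattice $\CS$ and $E\to\Ob_\CS$ for (V). The image
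of $\CS$ on the KSB family is a lattice, whose obstruction sheaf is the
restriction of $\Ob_\CS$. Choose a sublattice $\CS'$ of it that is small for
(KSB). Choose also a bundle $E'$ on the KSB stack with compatible surjections
onto $E$ and $\Ob_{\CS'}$.

A smoothing test for (KSB) with values in $E'$ gives one for (V) with values in
$E$. Conversely, take a smoothing test for (V) and any lift
$z'\in E'\otimes J/J^2$ of its element $z$. The class of $z'$ in
$\Ob_{\CS'}\otimes J/J^2$ differs from the obstruction class by an element of
$\partial\Gamma(U,\CS)\otimes J/J^2$. Since $\CS$ is small, a $J$-flow for (V)
removes the difference. The resulting family is again a KSB-deformation,
because $T$ is reduced. Adjoining variables to $T$ and $J$ lets $z'$ move
freely along $\ker(E'\to E)$. Hence the cone for (KSB) is the preimage of the
cone for (V), and the two classes agree. \qed

\end{document}
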